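# Class groups of almost all quadratic fields are generated below the GRH bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Under GRH, the class group of a number field with discriminant $\pm\Delta$ is generated by the prime ideals of norm $O(\log^2\Delta)$. Work since Bach has lowered the constant but not the exponent. We prove unconditionally that, for almost all real and imaginary quadratic fields, the prime ideals of norm at most $(\log\Delta)^{1.95}$ generate the class group, and that the resulting Cayley graph is an expander. The main ingredient is the equidistribution of square roots of very smooth numbers to square moduli.

## 1. Introduction

Let $K$ be a number field and $\Delta=\Delta_K$ the absolute value of its discriminant. Let $T_K$ be the least $T\ge1$ such that the prime ideals of norm at most $T$ generate the class group $\mathrm{Cl}(K)$.

### Previous results

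Under GRH, Bach [Ba] proved $T_K\le12\log^2\Delta$, and $T_K\le(4+o(1))\log^2\Delta$. Grenié and Molteni [GM1, GM2] lowered the constant to $4.01$, and then to $4-1/(2n)$ in degree $n$ with finitely many exceptions. For quadratic fields this is $\frac{15}4\log^2\Delta$. They suggest that the true constant may be $1$ or smaller. Belabas, Diaz y Diaz and Friedman [BDF] suggested that $T_K$ is $O((\log\Delta)^{1+\varepsilon})$ on average.

Also under GRH, Jao, Miller and Venkatesan [JMV] proved that the primes of norm at most $(\log\Delta)^A$ give an expanding Cayley graph when $A>2$. They asked what range is really needed.

Unconditional large sieve methods give results for almost all fields with larger exponents; see [DK, Di, LS]. For example, Lemke Oliver and Smith [LS] generate $\mathrm{Cl}(K)/\mathrm{Cl}(K)^p$, for a fixed prime $p$ exceeding the degree, by primes up to a large power of the logarithm of the discriminant bound.

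Zero-free half-planes $\operatorname{Re}s>\sigma_0$ for Hecke $L$-functions have recently been announced [OAI, L1], as have cases of GRH [L2]. Through the explicit formula these give at best the exponent $1/(1-\sigma_0)\ge2$. As far as I know, the bound $T_K=o(\log^2\Delta)$ for almost all quadratic fields was open even under GRH.

### New results

There are $\asymp X$ quadratic fields of each signature with $\Delta\le X$. Theorems 1 and 2 are unconditional and do not use the announcements just mentioned. In both, $\delta>0$ is an absolute constant and $C>0$ is arbitrary.

**Theorem 1.** Consider the quadratic fields with $\Delta\le X$.

(a) All but $O_C(X/(\log\log X)^C)$ of them satisfy
$$T_K\le(\log\Delta)^{1.95}.$$

(b) For all but $O(X^{1-\delta})$ of them, the prime ideals of norm at most $(\log\Delta)^{1.95}$ generate a subgroup containing $\mathrm{Cl}(K)^4$. This is the whole group when the class number is odd, for instance when $\Delta$ is prime.

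We deduce this from a prime ideal theorem that holds for all class group characters simultaneously. Put $\delta_\chi=1$ if $\chi$ is trivial and $\delta_\chi=0$ otherwise.

**Theorem 2.** Fix $A\ge1.95$ and $B\ge1$, and put $y=(\log X)^A$. For quadratic fields with $X<\Delta\le2X$ and characters $\chi$ of $\mathrm{Cl}(K)$, consider the inequality
$$\Big|\sum_{N\mathfrak p\le y}\chi(\mathfrak p)-\delta_\chi\pi(y)\Big|\le\frac{5\pi(y)}{(\log y)^B}.\tag{1}$$

(a) For all but $O_{A,B,C}(X/(\log\log X)^C)$ fields, (1) holds for every $\chi$.

(b) For all but $O_{A,B}(X^{1-\delta})$ fields, (1) holds for $\chi=1$ and for every $\chi$ with $\chi^4\ne1$.

The character sums in (1) are the eigenvalues of the Cayley graph. So for almost all fields, every nontrivial eigenvalue is $o(1)$ times the degree. For imaginary $K$ this graph is, apart from loops, the isogeny graph of elliptic curves with complex multiplication by $\mathcal O_K$ studied in [JMV].

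For the mean value of $T_K$ we also need a crude bound in the exceptional fields.

**Theorem 3.** Suppose there is $\sigma_0\in[\frac12,1)$ such that $L(s,\chi)\ne0$ in $\operatorname{Re}s>\sigma_0$ for all class group characters of all quadratic fields. Then the mean of $T_K$ over the quadratic fields with $\Delta\le X$ is $O((\log X)^{1.95})$.

The hypothesis follows from GRH. It is also a special case of the result announced in [L1].

We do not reach the exponent $1+\varepsilon$, and we treat only quadratic fields. Removing the exceptional set would improve Ankeny's GRH bound [An] for the least quadratic non-residue $n(q)$. Indeed, genus theory gives $T_{\mathbb Q(\sqrt{-q})}\ge n(q)$ for primes $q\equiv1\pmod4$.

### Method

Following Linnik [Li], we amplify by products of small primes. There are about $N^{1-1/A}$ such products up to $N$. As in [HP], averaging over the fields leads to counting solutions of $x^2-dz^2=n$ with $|d|\asymp X$. Here $n\le N$ runs over these products.

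The diagonal term is acceptable only when $N^{1-1/A}>X$. For $A<2$ this forces $N>X^2$, and then $x$ runs over an interval shorter than the modulus $z^2$. We must therefore show that the square roots of $n$ modulo $z^2$ are equidistributed. There are fewer values of $n$ than residue classes, so the usual bilinear bound is trivial.

We factor $n=ab$ and use the average over $z$ twice. In an $L^2$ sense, small multiples of square roots of the $a$'s occupy more than $z^{1.2}$ classes. Sums of two square roots of the $b$'s occupy at least about $z$ classes. The product exceeds $z^2$, which gives cancellation. An auxiliary split prime makes the main terms cancel exactly.

### Notation

Fix $A,B$ as in Theorem 2 and let $X$ be large. Implied constants may depend on $A$ and $B$. We write $f\lesssim g$ if $|f|\ll_\varepsilon X^\varepsilon g$ for every $\varepsilon>0$. The symbol $\mathbb E$ denotes an average, and $e(t)=e^{2\pi it}$. Put
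$$\theta=\tfrac{19}{39},\qquad \tau=(\log y)^{-B},\qquad L=\exp\big((\log X)^{2/3}\big),\qquad\delta_0=5\cdot10^{-7}.$$

Let $\mathcal P$ be the set of primes in $(\tau y,y]$, and $P=|\mathcal P|$. Let $\mathcal L$ be the set of primes in $(L/2,L]$. Let $k$ be the largest even integer with $y^k\le X^{2.054}$. Since $\log X\le y^{1-\theta}$, we have
$$k/P\le5y^{-\theta},\qquad y\lesssim1,\qquad L\lesssim1,\qquad (c/\tau)^k\lesssim1\ \text{ for each fixed }c>0.\tag{2}$$

Let $\mathcal N_j$ be the set of products of $j$ distinct primes of $\mathcal P$. For a class group character put $\lambda_\chi(n)=\sum_{N\mathfrak a=n}\chi(\mathfrak a)$. This function is real and multiplicative, and $|\lambda_\chi(p)|\le2$.

We use standard tools from [IK]: the divisor bound, the large sieve, the Siegel–Walfisz theorem, the convexity bound and the explicit formula. We also use **Burgess's theorem** [Bu]: for a non-principal character $\psi$ to a cube-free modulus $q$, and any integer $r\ge1$,
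$$\sum_{t\le Y}\psi(t)\ll_{r,\varepsilon}Y^{1-1/r}q^{(r+1)/(4r^2)+\varepsilon}.\tag{3}$$

## 2. An amplified moment

Sections 2–4 prove the following estimate.

**Proposition 4.** Uniformly for $\ell\in\mathcal L$,
$$\sum_K\ \sum_{\chi\in\widehat{\mathrm{Cl}(K)}}|1-\chi(\mathfrak l)^2|^2\Big(\frac1{2P}\sum_{p\in\mathcal P}\lambda_\chi(p)\Big)^k\lesssim X^{1-\delta_0}.$$
Here $K$ runs over the quadratic fields with $X<\Delta\le2X$ in which $(\ell)=\mathfrak l\bar{\mathfrak l}$ splits.

Fix $\ell\in\mathcal L$ and a sign $\sigma=\pm1$. We treat the fields $\mathbb Q(\sqrt d)$ with $\sigma d>0$.

### 2.1. A positive trace formula

Fix an even $w\in C_c^\infty((-\frac12,\frac12))$ with $\int w=1$ and nonnegative Fourier transform. If $\sigma=1$, define $v$ by $v(\sinh t)=w(t)$. If $\sigma=-1$, put $v(\sin t)=w(t)$ for $|t|\le\pi/2$, and $v=0$ outside $[-1,1]$. In both cases $v$ is smooth, even and supported in $[-0.53,0.53]$.

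Let $d$ be an integer with $\sigma d>1$ and $(\frac d\ell)=1$. Let $n\geq 1$ be squarefree and coprime to $2\ell$. For $i\in\{0,1\}$ we always write $m=\ell^{2i}n$. Define
$$r_{d,i}(n)=\sum_{\substack{x\ge1,\ z\in\mathbb Z\\x^2-dz^2=m,\ \ \ell\nmid\gcd(x,z)}}v\big(z\sqrt{|d|/m}\big).$$

Suppose that $d$ is not a square. It need not be squarefree. Let $\mathcal O=\mathbb Z[\sqrt d]$, and let $J$ be its group of invertible fractional ideals. Put $\mathbb T=\mathbb R$ if $d>0$, and $\mathbb T=\mathbb R/\pi\mathbb Z$ if $d<0$.

For $\gamma\in\mathbb Q(\sqrt d)$ of positive norm, define $t(\gamma)\in\mathbb T$ by $t(\gamma)=\log(|\gamma|/\sqrt{N\gamma})$ if $d>0$, and by $t(\gamma)=\arg\gamma$ if $d<0$. The group
$$G_d=(J\times\mathbb T)\big/\{(\gamma\mathcal O,-t(\gamma)):N\gamma>0\}$$
is compact and abelian. Give it the measure induced by counting measure times Lebesgue measure.

Its volume $V_d$ is $\pi h(4d)$ if $d<0$. If $d>0$ it is $h^+(4d)\log\epsilon_d$, where $h^+$ is the narrow class number and $\epsilon_d>1$ is the least unit of norm one. In both cases Dirichlet's class number formula gives
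$$V_d=2\sqrt{|d|}\,L\big(1,(\tfrac{4d}\cdot)\big)\ll\sqrt{|d|}\log|d|.\tag{4}$$

For a character $\xi$ of $G_d$, write $\xi(\mathfrak a)=\xi(\mathfrak a,0)$ and
$$\widehat w(\xi)=\int w(t)\overline{\xi(\mathcal O,t)}\,dt\ge0.$$
Let $\lambda_\xi(n)$ be the sum of $\xi(\mathfrak a)$ over the invertible integral ideals of norm $n$. It is multiplicative. Since $\mathfrak a\bar{\mathfrak a}=(N\mathfrak a)$, we have $\xi(\bar{\mathfrak a})=\overline{\xi(\mathfrak a)}$. Hence $\lambda_\xi(p)\in[-2,2]$. Write $\ell\mathcal O=\mathfrak l\bar{\mathfrak l}$.

**Lemma 5.** For nonsquare $d$ as above,
$$2r_{d,0}(n)-r_{d,1}(n)=\frac1{V_d}\sum_\xi\widehat w(\xi)\,|1-\xi(\mathfrak l)^2|^2\,\lambda_\xi(n).$$

*Proof.* Consider the function
$$(\mathfrak a,t)\longmapsto\sum_{\substack{\gamma\bmod\pm1\\\gamma\mathcal O=\mathfrak a,\ N\gamma>0}}w(t+t(\gamma)).$$
It is smooth on $G_d$. By unfolding, its Fourier series is $V_d^{-1}\sum_\xi\widehat w(\xi)\xi$, and this converges absolutely.

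For $\gamma=x+z\sqrt d$ of norm $m$ with $x>0$, we have $w(t(\gamma))=v(z\sqrt{|d|/m})$. Set $t=0$. Summing over the invertible ideals $\mathfrak a$ of norm $n$ gives $r_{d,0}(n)$. Summing over the ideals $\mathfrak a\mathfrak l^2$ and $\mathfrak a\bar{\mathfrak l}^2$ gives $r_{d,1}(n)$. Finally,
$$2-\xi(\mathfrak l)^2-\xi(\bar{\mathfrak l})^2=|1-\xi(\mathfrak l)^2|^2.\qquad\square$$

If $d$ is squarefree, the characters $\chi$ of $\mathrm{Cl}(\mathbb Q(\sqrt d))$ give distinct characters $\xi(\mathfrak a,t)=\chi(\mathfrak a\mathcal O_K)$. These satisfy $\widehat w(\xi)=1$ and $\lambda_\xi(p)=\lambda_\chi(p)$ for odd $p$.

### 2.2. An amplifier supported on squarefree numbers

Choose $k$ primes of $\mathcal P$ independently and uniformly. Let $\varpi_j$ be the probability that exactly $j$ primes occur an odd number of times.

This event requires $(k-j)/2$ steps at which the chosen prime has so far occurred an odd number of times. Each such step has conditional probability at most $k/P$. So by (2),
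$$\varpi_j\le2^k(k/P)^{(k-j)/2}\lesssim\big(y^j/X^{2.054}\big)^{\theta/2}.\tag{5}$$

Let $\lambda$ be multiplicative with $\lambda(p)\in[-2,2]$. Take independent random signs $\epsilon_p$ with mean $\lambda(p)/2$. Expanding the power and using $\epsilon_p^2=1$ gives the equality below, and Jensen's inequality gives the rest:
$$\sum_{j=0}^k\frac{\varpi_j}{2^j}\,\mathbb E_{n\in\mathcal N_j}\lambda(n)=\mathbb E\Big(\frac1P\sum_{p\in\mathcal P}\epsilon_p\Big)^k\ge\Big(\frac1{2P}\sum_{p\in\mathcal P}\lambda(p)\Big)^k\ge0.\tag{6}$$

### 2.3. Reduction to a counting problem

Fix a smooth $W\ge0$ supported in $[\frac18,4]$, with $W=1$ on $[\frac14,2]$. Put
$$R_i(n)=\sum_{d:\,(\frac d\ell)=1}W(\sigma d/X)\,r_{d,i}(n),\qquad R(n)=2R_0(n)-R_1(n).$$
The sum includes square values of $d$.

Only $|z|\le2\sqrt{m/X}$ can contribute. For $n=1$ this forces $z=0$, so $R(1)\ll X$.

Now let $1<n\le X^3$. Then $z\ne0$. For $z\ge1$, let $R_i(n;z)$ be the contribution of $\pm z$. The variable $x\asymp\sqrt m$ lies in an interval of length $O(Xz^2/\sqrt m)$ and satisfies $x^2\equiv m\pmod{z^2}$. This congruence has $\lesssim1$ solutions, because $n$ is squarefree and $\ell\nmid z$ when $i=1$. Hence
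$$R_i(n;z)\lesssim1+X/\sqrt n,\qquad R(n)\lesssim\sqrt{n/X}+\sqrt X.\tag{7}$$

The following is the main estimate of the paper. It is proved in Section 4.

**Proposition 6.** If $X^{2.01}\le y^j\le X^{2.054}$, then $\mathbb E_{n\in\mathcal N_j}R(n)\lesssim X^{1/2-\delta_0}$.

*Proof of Proposition 4.* We first claim that
$$\sum_{j=0}^k\frac{\varpi_j}{2^j}\,\mathbb E_{n\in\mathcal N_j}R(n)\lesssim X^{1/2-\delta_0}.\tag{8}$$
By (5), the term $j=0$ is $\lesssim X^{1-1.027\theta}\le X^{0.4997}$. By (5) and (7), each term with $1<y^j<X^{2.01}$ is $\lesssim X^{0.505-0.022\theta}\le X^{0.495}$. Proposition 6 covers the other terms. This proves (8).

Square values $d=f^2$ contribute $\lesssim1$ to (8). For $n>1$ this follows from $(x-fz)(x+fz)=m$ and the divisor bound. For $n=1$ they contribute $O(\varpi_0\sqrt X)$.

For the remaining $d$, apply Lemma 5 and (6). Every pair $(d,\xi)$ contributes a nonnegative amount to (8). A field with $X<\Delta\le2X$ equals $\mathbb Q(\sqrt d)$ for a squarefree $d$ with $X/4<|d|\le2X$. Keep only these $d$ and their class group characters, and use (4). Adding the two signs $\sigma$ finishes the proof. $\square$

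## 3. Square roots to square moduli

The first lemma is a counting variant of the large sieve for square moduli of Baier and Zhao [BZ]. We prove the form that we need.

**Lemma 7.** Let $2\le Z\le X$, and let $\mathcal S$ be a set of integers in $[1,Z^{5/2}]$. Then
$$\sum_{Z<z\le2Z}\#\{(n,n')\in\mathcal S^2:n\equiv n'\ (\mathrm{mod}\ z^2)\}\lesssim Z|\mathcal S|+Z^{-1/2}|\mathcal S|^2.$$

*Proof.* Put $M=Z^{5/2}$ and
$$F(\alpha)=\sum_{n\in\mathcal S}e(\alpha n),\qquad\Theta(\alpha)=\sum_{1\le r\le\sqrt Z}\ \sum_{Z<z\le2Z}e(\alpha rz^2).$$
The pairs with $n=n'$ contribute $O(Z|\mathcal S|)$. The others contribute at most $2\int_0^1|F|^2|\Theta|$.

Suppose that $|\alpha-b/q|\le q^{-2}$ with $(b,q)=1$ and $q\le M$. Apply Cauchy's inequality in $r$, Weyl differencing in $z$ and the divisor bound. This gives
$$|\Theta(\alpha)|^2\lesssim Z^2+Z^{1/2}\sum_{1\le t\le2Z^{3/2}}\min(Z,\|t\alpha\|^{-1})\lesssim Z^3\Big(\frac1q+\frac1Z+\frac qM\Big).$$
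The last step uses the standard bound $\sum_{t\le Y}\min(Z,\|t\alpha\|^{-1})\ll(Y/q+1)(Z+q\log 2q)$.

For $1\le U\le Z$, let $\mathfrak M(U)\subset\mathbb R/\mathbb Z$ be the union of the arcs $|\alpha-b/q|\le U/(qM)$ with $q\le U$. Dirichlet's approximation theorem with parameter $M/U$ shows that
$$\Theta(\alpha)\lesssim Z^{3/2}U^{-1/2}\qquad(\alpha\notin\mathfrak M(U)).$$
By Parseval, the complement of $\mathfrak M(Z)$ therefore contributes $\lesssim Z|\mathcal S|$.

Next, summing over all $b\bmod q$ and using the divisor bound gives
$$\int_{\mathfrak M(U)}|F|^2\le\frac{2U}M\sum_{q\le U}\#\{(n,n')\in\mathcal S^2:q\mid n-n'\}\lesssim\frac UM\big(U|\mathcal S|+|\mathcal S|^2\big).$$
Decompose $\mathfrak M(Z)$ dyadically in $U$, using the trivial bound $\Theta\ll Z^{3/2}$ on $\mathfrak M(1)$. Its contribution is
$$\lesssim\max_{U\le Z}\frac{U^{1/2}}Z\big(U|\mathcal S|+|\mathcal S|^2\big)\le Z^{1/2}|\mathcal S|+Z^{-1/2}|\mathcal S|^2.\qquad\square$$

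We combine this with the additive energy of modular square roots. The use of that energy for bilinear sums comes from [DKSZ, KSSZ].

Below, a star restricts a sum to units, and $\bar g$ is the inverse of $g$. A unit modulo $q$ has at most $2^{\omega(q)+1}$ square roots.

**Lemma 8.** Let $2\le Z\le X$ and $H\ge1$. Let $\mathcal A\subset[1,Z^{5/2}/H^2]$ and $\mathcal B\subset[1,X^3]$ be nonempty sets of squarefree integers. For each integer $z\in(Z,2Z]$, choose a modulus $q_z\in\{z^2,\ell z^2\}$, units $c_z,g_z$ modulo $q_z$, and coefficients $|\beta_z(b,\nu)|\le1$. Put
$$\Gamma_z(u)=\sum_{b\in\mathcal B}\ \sum^{*}_{\nu^2\equiv\bar g_zb\ (q_z)}\beta_z(b,\nu)\,e(c_zu\nu/q_z).$$
Then
$$\sum_{Z<z\le2Z}\ \sum_{1\le|h|\le H}\ \sum_{a\in\mathcal A}\ \sum^{*}_{\mu^2\equiv g_za\ (q_z)}|\Gamma_z(h\mu)|^2\lesssim ZH|\mathcal A||\mathcal B|^2E^{1/2},$$
where
$$E=\Big(\frac Z{H|\mathcal A|}+Z^{-1/2}\Big)\Big(1+\frac Z{|\mathcal B|^2}\Big).$$

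*Proof.* Let $\alpha_z(u)$ count the triples $(h,a,\mu)$ in the sum with $h\mu\equiv u\pmod{q_z}$. By Cauchy's inequality the left side is at most $(\Sigma_2\Sigma_4)^{1/2}$, where
$$\Sigma_2=\sum_z\sum_{u\bmod q_z}\alpha_z(u)^2,\qquad\Sigma_4=\sum_z\sum_{u\bmod q_z}|\Gamma_z(u)|^4.$$

If $h\mu\equiv h'\mu'\pmod{q_z}$, then $h^2a\equiv h'^2a'\pmod{z^2}$. The integer $h^2a\le Z^{5/2}$ determines $|h|$ and $a$. So Lemma 7 gives
$$\Sigma_2\lesssim ZH|\mathcal A|+Z^{-1/2}H^2|\mathcal A|^2.$$

By orthogonality, $\sum_u|\Gamma_z(u)|^4$ is at most $q_z$ times the number of quadruples $(b_s,\nu_s)_{s\le4}$ with $\nu_1+\nu_2\equiv\nu_3+\nu_4\pmod{q_z}$.

The product of the eight forms $t_1\pm t_2\pm t_3\pm t_4$ is even in each variable. It therefore equals $\Pi(t_1^2,\dots,t_4^2)$ for a homogeneous integer polynomial $\Pi$ of degree four. The congruence on the $\nu_s$ implies that $z^2\mid\Pi(b_1,\dots,b_4)$.

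If $\Pi(b_1,\dots,b_4)\ne0$, the divisor bound leaves $\lesssim1$ choices for $z$. If $\Pi(b_1,\dots,b_4)=0$, some signed sum of the real numbers $\sqrt{b_s}$ vanishes. Square roots of distinct squarefree integers are linearly independent over $\mathbb Q$, so the $b_s$ are then equal in pairs. Hence
$$\Sigma_4\lesssim Z^2\big(|\mathcal B|^4+Z|\mathcal B|^2\big).$$
Multiplying the two bounds proves the lemma. $\square$

## 4. Proof of Proposition 6

Write
$$N=y^j=X^{2+2\eta},\qquad0.005\le\eta\le0.027.$$
Every $n\in\mathcal N_j$ satisfies $\tau^jN\le n\le N$. By (2), both $n$ and $m$ equal $NX^{o(1)}$.

### 4.1. Poisson summation

Let $\Omega_i(n,z)$ be the set of $x\bmod\ell z^2$ such that $z^2\mid x^2-m$ and $(x^2-m)/z^2$ is a nonzero square modulo $\ell$. If $i=1$ and $\ell\mid z$, we instead take this set to be empty.

Eliminate $d=(x^2-m)/z^2$, apply Poisson summation to $x$ modulo $\ell z^2$, and change variables to $u=\sigma(x^2-m)/(Xz^2)$. This gives
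$$R_i(n;z)=\frac X\ell\sum_{h\in\mathbb Z}S_i(h;n,z)\,I(h;m,z),\tag{9}$$
where
$$S_i(h;n,z)=\sum_{x\in\Omega_i(n,z)}e\Big(\frac{hx}{\ell z^2}\Big)\lesssim1$$
and
$$I(h;m,z)=\int W(u)\,v\big(z\sqrt{Xu/m}\big)\,e\Big(-\frac{h\,x(u)}{\ell z^2}\Big)\frac{du}{x(u)},\qquad x(u)=\sqrt{m+\sigma Xz^2u}.$$
On the support of the integrand, $x(u)\asymp\sqrt m$.

### 4.2. The zero frequency

Let $\rho(z)$ be the number of roots of $x^2\equiv n\pmod{z^2}$ if $\ell\nmid z$, and put $\rho(z)=0$ if $\ell\mid z$. Write $z=\ell^az'$ with $\ell\nmid z'$, and put $\epsilon=(\frac n\ell)$. Then $|\Omega_i(n,z)|=\omega_i(a)\rho(z')$, where
$$\omega_0(0)=\frac{\ell-2-\epsilon}2,\qquad\omega_0(a)=\frac{(1+\epsilon)(\ell-1)}2\quad(a\ge1),$$
$$\omega_1(0)=\ell-1,\qquad\omega_1(a)=0\quad(a\ge1).$$

For the first value, note that $x^2-t^2\equiv n\pmod\ell$ has $\ell-1$ solutions, of which $1+\epsilon$ have $t=0$. For the second, each of the $1+\epsilon$ roots modulo $\ell^{2a}$ has $(\ell-1)/2$ admissible lifts modulo $\ell^{2a+1}$. The values of $\omega_1$ are immediate. Consequently
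$$2\sum_{a\ge0}\omega_0(a)\ell^{-a}=\ell-1=\sum_{a\ge0}\omega_1(a)\ell^{-a}.\tag{10}$$

Put $Y_1=X^{0.499+\eta}$ and $\kappa=10^{-3}$. We claim that there is $c=c(n,\ell)$ such that
$$\sum_{z\le Y}\rho(z)-cY\lesssim Y^{1-\kappa/2}Y_1^{\kappa/2}\qquad\text{for all }Y>0.\tag{11}$$

The character $\psi=(\frac{4n}\cdot)$ is non-principal and has cube-free modulus $4n$. Since $0.25025(2+2\eta)<0.4981+\eta$, the bound (3) with $r=1000$ gives
$$\sum_{t\le Y}\psi(t)\ll Y^{1-\kappa}Y_1^\kappa.$$
For $Y\ge Y_1$, apply the hyperbola method, splitting the variable of $\psi$ at $U=\sqrt{YY_1}$. We obtain
$$\sum_{t\le Y}(1*\psi)(t)-L(1,\psi)Y\ll U+Y(Y_1/U)^\kappa\ll Y^{1-\kappa/2}Y_1^{\kappa/2}.$$
For $Y<Y_1$ the left side is trivially $\lesssim Y\le Y^{1-\kappa/2}Y_1^{\kappa/2}$.

Now write $\rho=1*\psi*\phi$. For $p\nmid2n\ell$ we have $\rho(p^a)=1+\psi(p)$ for all $a\geq1$, so the Euler factor of $\phi$ is $1-p^{-2s}$. At the other primes, $\rho(p^a)\le4$. Hence $\sum_t|\phi(t)|t^{-3/4}\lesssim1$, and convolution with $\phi$ proves (11).

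We have $I(0;m,z)=m^{-1/2}\Phi(z\sqrt{X/m})$, where
$$\Phi(s)=\int W(u)\,v(s\sqrt u)\,(1+\sigma s^2u)^{-1/2}\,du$$
is a fixed smooth function of compact support. By (11) and partial summation, the terms with $h=0$ contribute to $R_i(n)$ the amount
$$\frac{c\sqrt X}\ell\Big(\int_0^\infty\Phi\Big)\sum_{a\ge0}\omega_i(a)\ell^{-a},$$
with an error
$$\lesssim\sqrt X\,\big(Y_1/\sqrt{N/X}\big)^{\kappa/2}=X^{1/2-\delta_0}.$$
By (10), the main terms cancel in $R=2R_0-R_1$. So the zero frequency contributes $\lesssim X^{1/2-\delta_0}$ to $R(n)$.

### 4.3. The nonzero frequencies

We treat $i=0$ and $i=1$ separately, by the same argument.

**Step 1: truncation.** For each $z$, we have $R_i(n;z)\lesssim1$ by (7), and the term $h=0$ in (9) is also $\lesssim1$. So the nonzero frequencies with $z\le X^{0.499}$ contribute $\lesssim X^{0.499}$. Split the remaining $z$ into ranges $Z<z\le2Z$ with
$$X^{0.499}\le Z\le2\ell X^{1/2+\eta}.$$

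Put $\varepsilon_0=10^{-5}$ and $H=X^{\eta+\varepsilon_0}$. The phase in $I$ has $u$-derivative of size $\asymp|h|X/(\ell\sqrt m)$. Its higher derivatives are bounded by constant multiples of that quantity. The amplitude and all its derivatives are $O(m^{-1/2})$. Repeated integration by parts shows that the terms with $|h|>H$ contribute $O(X^{-10})$.

**Step 2: factorization of $n$.** Fix $Z$. Let $j_1$ be the largest integer with $y^{j_1}\le Z^{5/2}/H^2$, and put $j_2=j-j_1$. Then $j_1\ge1$, and
$$y^{j_2}\ge NH^2Z^{-5/2}\ge X^{3/4}.$$

Partition $\mathcal P=\mathcal P_1\sqcup\mathcal P_2$ with $|\mathcal P_1|=\lfloor P/2\rfloor$. Let $\mathcal A$ be the set of products of $j_1$ distinct primes of $\mathcal P_1$. Let $\mathcal B$ be the set of products of $j_2$ distinct primes of $\mathcal P_2$.

If the partition, and then $a\in\mathcal A$ and $b\in\mathcal B$, are chosen uniformly, then $ab$ is uniform in $\mathcal N_j$ by symmetry. So it suffices to bound, for every partition,
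$$\mathcal E=\frac X{|\mathcal A||\mathcal B|}\sum_{Z<z\le2Z}\ \sum_{1\le|h|\le H}\Big|\sum_{a\in\mathcal A}\sum_{b\in\mathcal B}S_i(h;ab,z)\,I(h;\ell^{2i}ab,z)\Big|.$$

By (2) and the inequality $\binom st\ge(s/t)^t$, we have $|\mathcal A|\gtrsim(Z^{5/2}/H^2)^\theta$ and $|\mathcal B|\gtrsim X^{3\theta/4}$. Since $\theta<\frac12$, it follows that $H|\mathcal A|\gtrsim Z^{95/78}$. Also $|\mathcal B|^2\ge Z$. So the quantity $E$ of Lemma 8 satisfies
$$E\lesssim Z^{-17/78}.\tag{12}$$

**Step 3: separation of the arithmetic variables.** Put $q=q_z=z^2$ if $\ell\nmid z$, and $q=q_z=\ell z^2$ if $\ell\mid z$. We claim that
$$S_i(h;n,z)=\sum^{*}_{\nu^2\equiv n\ (q)}\Lambda\cdot e(c_zh\nu/q),\qquad|\Lambda|\le\ell,\tag{13}$$
where $c_z$ is a unit modulo $q$. Apart from $h$ and $z$, the factor $\Lambda$ depends only on $n\bmod\ell$ in the first case, and only on $\nu\bmod\ell$ in the second. All roots are units because $n$ is squarefree and prime to $\ell$.

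If $\ell\nmid z$, the Chinese remainder theorem gives (13) with $c_z=\ell^i\bar\ell$ and
$$\Lambda=\sum_{x\bmod\ell:\ (\frac{x^2-m}\ell)=1}e(h\bar z^2x/\ell).$$

If $\ell\mid z$, take $c_z=1$. For $i=1$ take $\Lambda=0$. For $i=0$, each square root of $n$ modulo $z^2$ lifts to a unique root $\nu$ modulo $q$. The elements of $\Omega_0$ are then the classes $\nu+tz^2$ with $(\frac{2\nu t}\ell)=1$. This gives (13), with $\Lambda$ the sum of $e(ht/\ell)$ over those $t\bmod\ell$.

Next let $g$ run through representatives of the units modulo squares in $\mathbb Z/q\mathbb Z$. The number of representatives equals the number of square roots of $1$. If $ab$ is a unit square, exactly one $g$ makes both $ga$ and $\bar gb$ squares. Therefore, for any function $\varphi$ modulo $q$,
$$\sum^{*}_{\nu^2\equiv ab}\varphi(\nu)=\mathbb E_g\sum^{*}_{\mu^2\equiv ga}\ \sum^{*}_{\nu^2\equiv\bar gb}\varphi(\mu\nu).$$
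Both sides vanish if $ab$ is not a unit square.

Insert this into (13). Split the sum over $(b,\nu)$ according to $b\bmod\ell$ if $\ell\nmid z$, and according to $\nu\bmod\ell$ if $\ell\mid z$. On each part, $\Lambda$ does not depend on $(b,\nu)$. For each $z$, choose the part and the representative $g=g_z$ that contribute most after summing absolute values over $h,a,\mu$. Since $\ell\lesssim1$, we obtain
$$\mathcal E\lesssim\frac X{|\mathcal A||\mathcal B|}\sum_{z,h,a}\ \sum^{*}_{\mu^2\equiv g_za}\Big|\sum_{b}\sum^{*}_{\nu^2\equiv\bar g_zb}\beta_z(b,\nu)\,e\Big(\frac{c_zh\mu\nu}{q_z}\Big)I(h;\ell^{2i}ab,z)\Big|.\tag{14}$$
Here $\beta_z(b,\nu)\in\{0,1\}$ is independent of $h$, $a$ and $\mu$.

**Step 4: separation of the smooth weight.** Choose a smooth cutoff that equals $1$ on $[\log(\tau^jN),\log N]$, vanishes at distance more than $1$ from that interval, and is bounded together with its derivative. Let $f_{h,z}(s)$ be this cutoff times $I(h;\ell^{2i}e^s,z)$.

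Put $T=H\sqrt N/Z^2$. Then $T\ge1$ for large $X$. Differentiating under the integral gives
$$f_{h,z}\lesssim N^{-1/2},\qquad f_{h,z}'\lesssim TN^{-1/2}.$$
The support has length $O(\log X)$, so Plancherel's theorem gives
$$\int|\widehat f_{h,z}(t)|^2(1+t^2/T^2)\,dt\lesssim N^{-1}.$$

Apply Fourier inversion at $s=\log a+\log b$, and then Cauchy's inequality in $t$. The square of the absolute value in (14) is
$$\lesssim\frac1N\int|\Gamma_{z,t}(h\mu)|^2\frac{dt}{1+t^2/T^2},$$
where $\Gamma_{z,t}$ is the sum in Lemma 8 with coefficients $\beta_z(b,\nu)e(t\log b)$.

**Step 5: conclusion.** There are $\lesssim ZH|\mathcal A|$ tuples $(z,h,a,\mu)$ in (14). Apply Cauchy's inequality to them, and then Lemma 8 for each $t$. This gives
$$\mathcal E\lesssim\frac X{|\mathcal A||\mathcal B|}(ZH|\mathcal A|)^{1/2}\Big(\frac TN\,ZH|\mathcal A||\mathcal B|^2E^{1/2}\Big)^{1/2}=XH^{3/2}N^{-1/4}E^{1/4}.$$
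By (12),
$$\mathcal E\lesssim X^{1/2+\eta+3\varepsilon_0/2}\,Z^{-17/312}.$$

Now $\eta+3\varepsilon_0/2\le0.027015$, while $0.499\cdot17/312>0.02718$. Hence $\mathcal E\lesssim X^{0.4999}$. Summing over the $O(\log X)$ values of $Z$ and adding the zero frequency proves Proposition 6. $\square$

## 5. Finding the auxiliary prime

To apply Proposition 4 to a character $\chi$, we need a split prime $\ell\in\mathcal L$ with $|1-\chi(\mathfrak l)^2|\ge1$. We must also treat the real characters, which that proposition does not detect. Classical methods suffice for both tasks.

### 5.1. Quadratic Dirichlet characters

Let $(\mathcal Q,Q)$ be either $(\mathcal P,y)$ or $(\mathcal L,L)$. Call a fundamental discriminant $D\ne1$ *$\mathcal Q$-biased* if
$$\Big|\sum_{p\in\mathcal Q}\Big(\frac Dp\Big)\Big|>\tau|\mathcal Q|.$$
Call it *biased* if it is $\mathcal P$-biased or $\mathcal L$-biased.

**Lemma 9.** There are $O(X^{19/20})$ biased $D$ with $|D|\le2X$. For every $C>0$,
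$$\sum_{\substack{D\text{ biased}\\|D|\le2X}}\frac1{|D|}\ll_C(\log\log X)^{-C}.\tag{15}$$
Under the hypothesis of Theorem 3, this sum is $O(\exp(-(\log X)^c))$ for some $c>0$.

*Proof.* Put $u=|\mathcal Q|\asymp Q/\log Q$. Suppose that $Q^8\le Y\le2X$, and let $r=\lfloor\log Y/(4\log Q)\rfloor$.

Expand the $2r$-th moment over all integers $|D|\le Y$. At most $(2ru)^r$ tuples of primes have square product. Every other tuple gives a non-principal character in $D$ of modulus at most $Q^{2r}$. So
$$\sum_{|D|\le Y}\Big(\sum_{p\in\mathcal Q}\Big(\frac Dp\Big)\Big)^{2r}\le3Y(2ru)^r+(uQ)^{2r}.$$
Since $r\le\log X\le Q^{20/39}$, we have $2r/(\tau^2u)\le Q^{-2/5}$ for large $X$. Also $r\ge\log Y/(8\log Q)$. The number of $\mathcal Q$-biased $D$ with $|D|\le Y$ is therefore at most
$$3YQ^{-2r/5}+(Q/\tau)^{2r}\ll Y^{19/20}.$$

For $|D|\le Q^8$, apply the multiplicative large sieve to the sixteenth power of the sum over $\mathcal Q$:
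$$\sum_{q\le Q^8}\ \sum_{\psi\bmod q\text{ primitive}}\Big|\sum_{p\in\mathcal Q}\psi(p)\Big|^{32}\ll Q^{16}u^{16}.$$
Hence $O((\log Q)^{32B+16})$ such $D$ are $\mathcal Q$-biased. This proves the first assertion.

Let $D_0$ be the least absolute value of a $\mathcal Q$-biased discriminant. By partial summation, the $\mathcal Q$-biased discriminants contribute to (15)
$$\ll D_0^{-1/20}+D_0^{-1}(\log Q)^{32B+16}.$$
By the Siegel–Walfisz theorem, $D_0$ exceeds any fixed power of $\log Q$ when $X$ is large. Since $\log Q\ge\log\log X$, this proves (15).

Under the hypothesis of Theorem 3, $L(s,(\frac D\cdot))$ has no zero in $\operatorname{Re}s>\sigma_0$, because it is a factor of $\zeta_{\mathbb Q(\sqrt D)}$. The explicit formula gives
$$\sum_{p\in\mathcal Q}\Big(\frac Dp\Big)\ll Q^{\sigma_0}\log^2(Q|D|).$$
Thus $\log D_0\ge Q^{(1-\sigma_0)/3}$ for large $X$, and the last assertion follows. $\square$

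### 5.2. Non-real class group characters

The next argument is the Rankin–Selberg large sieve of Duke and Kowalski [DK]; compare [Di].

**Lemma 10.** There are $\lesssim1$ quadratic fields with $\Delta\le2X$ that have a non-real class group character $\psi$ with
$$\sum_{\ell\in\mathcal L}\lambda_\psi(\ell)\ge|\mathcal L|/3.\tag{16}$$

*Proof.* Let $\mathcal F$ be the set of these fields, so $|\mathcal F|\ll X$. Choose one such character $\psi_K$ for each $K\in\mathcal F$, and write $\lambda_K=\lambda_{\psi_K}$.

For $K\ne K'$, consider the class group character
$$\Psi=(\psi_K\circ N_{KK'/K})\,(\psi_{K'}\circ N_{KK'/K'})$$
of the biquadratic field $KK'$. This field has discriminant $O(X^4)$.

The two-dimensional Artin representations induced by $\psi_K$ and $\psi_{K'}$ are irreducible and self-dual. They are not isomorphic, because their determinants are the quadratic characters of $K$ and $K'$. Their tensor product is induced by $\Psi$ and has no trivial constituent. So $\Psi\ne1$, and $L(s,\Psi)$ is entire.

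For $p\nmid\Delta_K\Delta_{K'}$, the coefficient of $p^{-s}$ in $L(s,\Psi)$ is $\lambda_K(p)\lambda_{K'}(p)$. Comparing Euler products gives
$$\sum_{n\text{ squarefree}}\lambda_K(n)\lambda_{K'}(n)n^{-s}=L(s,\Psi)G(s),$$
where $G$ is holomorphic and $\lesssim1$ in $\operatorname{Re}s\ge\frac34$. Mellin inversion and the convexity bound on $\operatorname{Re}s=\frac34$ give
$$\sum_{n\text{ squarefree}}\lambda_K(n)\lambda_{K'}(n)e^{-n/M}\ll XM^{3/4}.$$
For $K=K'$ the same sum is $O(M\log^3M)$, since $|\lambda_K(n)|$ is at most the number of divisors of $n$.

Take $r=\lceil8\log X/\log L\rceil$ and $M=L^r$, so that $X^8\le M\le X^9$. Then
$$\sum_{n\text{ squarefree}}\Big(\sum_{K\in\mathcal F}\lambda_K(n)\Big)^2e^{-n/M}\lesssim|\mathcal F|M+|\mathcal F|^2XM^{3/4}\ll|\mathcal F|M.\tag{17}$$

Let $\mathcal M$ be the set of products of $r$ distinct primes of $\mathcal L$. Since $r\ll(\log X)^{1/3}$, we have $|\mathcal M|\gtrsim M$. Comparing sampling with and without replacement, (16) gives
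$$\mathbb E_{n\in\mathcal M}\lambda_K(n)\ge3^{-r}-O(2^rr^2/|\mathcal L|)\ge\tfrac12\,3^{-r}\gtrsim1.$$
By Cauchy's inequality, the left side of (17) is $\gtrsim M|\mathcal F|^2$. Hence $|\mathcal F|\lesssim1$. $\square$

## 6. Proofs of the theorems

**Proof of Theorem 2.** The primes $p\le\tau y$ and the prime ideals of degree two contribute at most $(2+o(1))\tau\pi(y)$ to the left side of (1). So it suffices to prove
$$\Big|\sum_{p\in\mathcal P}\lambda_\chi(p)-\delta_\chi P\Big|\le2\tau P.\tag{18}$$

Among the fields with $X<\Delta\le2X$, discard the following.

1. The fields whose discriminant is biased.
2. The fields counted in Lemma 10.
3. The fields with a character $\chi$ and a split prime $\ell\in\mathcal L$ such that $|1-\chi(\mathfrak l)^2|\ge1$ and $|\sum_{p\in\mathcal P}\lambda_\chi(p)|>\tau P$.

By Proposition 4 and (2), the third class has size
$$\lesssim|\mathcal L|\,(2/\tau)^kX^{1-\delta_0}\lesssim X^{1-\delta_0}.$$
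With Lemmas 9 and 10, we have discarded $O(X^{1-\delta})$ fields, where $\delta=\delta_0/2$.

Let $K$ be a remaining field, with discriminant $D$. For $\chi=1$ we have $\lambda_\chi(p)=1+(\frac Dp)$, so (18) holds. Also, $(\frac12+o(1))|\mathcal L|$ primes of $\mathcal L$ split in $K$, and $O(\log X)$ of them ramify.

Suppose that (18) fails for some $\chi\ne1$. Since $K$ is not in the third class, every split $\ell\in\mathcal L$ satisfies
$$\lambda_{\chi^2}(\ell)=2-|1-\chi(\mathfrak l)^2|^2>1.$$
Inert primes contribute zero, so $\psi=\chi^2$ satisfies (16). Since $K$ is not in the second class, $\chi^2$ is real. Thus $\chi^4=1$, which proves (b).

For (a), also discard the fields whose discriminant is divisible by a biased discriminant. By (15) there are $O_C(X/(\log\log X)^C)$ of these.

By genus theory, a character $\psi$ of order two satisfies
$$\lambda_\psi(p)=\Big(\frac{D_1}p\Big)+\Big(\frac{D_2}p\Big),$$
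where $D=D_1D_2$ is a factorization into fundamental discriminants different from $1$. In a remaining field, neither factor is biased. So $\psi$ satisfies (18) and does not satisfy (16).

The first fact settles the characters of order two. If $\chi$ has order four, the second fact applies to $\psi=\chi^2$, and the argument above shows that (18) cannot fail. This proves (a). $\square$

**Proof of Theorem 1.** Take $A=1.95$ and $B=1$. Suppose that $\chi\ne1$ is trivial on all prime ideals of norm at most $y$. Then $\sum_{N\mathfrak p\le y}\chi(\mathfrak p)$ equals the corresponding sum for the trivial character. For large $X$, (1) cannot hold for both characters.

Outside the exceptional set of Theorem 2(a) there is therefore no such $\chi$, and $T_K\le y\le(\log\Delta)^{1.95}$. Outside the exceptional set of Theorem 2(b), every such $\chi$ satisfies $\chi^4=1$, so the subgroup generated contains $\mathrm{Cl}(K)^4$. Summing over dyadic ranges of $\Delta$ proves both parts. $\square$

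**Proof of Theorem 3.** By the last assertion of Lemma 9, the exceptional set in Theorem 2(a) now has size $O(X\exp(-(\log X)^c))$ for some $c>0$.

For every quadratic field and every class group character, the explicit formula gives
$$\sum_{N\mathfrak p\le x}\chi(\mathfrak p)=\delta_\chi\operatorname{li}(x)+O\big(x^{\sigma_0}\log^2(x\Delta)\big).$$
Hence $T_K\ll(\log\Delta)^{3/(1-\sigma_0)}$ for every quadratic $K$. The exceptional fields therefore contribute $O(X)$ to $\sum_{X<\Delta\le2X}T_K$. The other fields contribute $O(X(\log X)^{1.95})$. Summing over dyadic ranges completes the proof. $\square$
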